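\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\vol{\operatorname{vol}}
\def\sol{\operatorname{sol}}
\def\dih{\operatorname{dih}}
\def\dev{\operatorname{dev}}
\def\conv{\operatorname{conv}}
\def\doct{\delta_{oct}}
\def\pt{\,\hbox{\it pt}}

\begin{document}
\title{The Kepler Conjecture for Balls of Nearly Equal Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Kepler bound $\pi/\sqrt{18}$ holds for packings of unequal balls in three dimensions, provided that neighboring balls have nearly the same radius.
\end{abstract}

\section{Overview}

Here we state the results and derive them from one inequality about finite packings.

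\begin{theorem}\label{main}
There is an absolute constant $\epsilon>0$ such that every packing of balls in $\R^3$ with radii in $[1,1+\epsilon]$ has upper density at most $\pi/\sqrt{18}$.
\end{theorem}

The case of congruent balls is the Kepler conjecture, proved by Hales with Ferguson \cite{Kep,DSP,Fly}. The face-centered cubic packing attains the bound. We shall prove a stronger statement, in which only neighboring balls are compared.

Write $B(x,r)$ for the open ball with center $x$ and radius $r$. A \emph{packing} is a set $V\subset\R^3$ of \emph{vertices}, with radii $r_v>0$, such that the balls $B(v,r_v)$ are disjoint. Thus
$$h(u,v)=\frac{|u-v|}{r_u+r_v}\ge1\qquad(u\ne v).$$
The \emph{halo} of $v$ is $B(v,\sqrt2\,r_v)$. Two distinct vertices are \emph{adjacent} if their halos meet. The packing is \emph{$\epsilon$-graded} if $r_u\le(1+\epsilon)r_v$ whenever $u$ and $v$ are adjacent. The ratio of the largest radius to the smallest is not restricted.

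\begin{theorem}\label{finite}
There is an absolute constant $\epsilon>0$ such that every finite nonempty $\epsilon$-graded packing satisfies
$$\sum_{v\in V}\vol B(v,r_v)<\frac{\pi}{\sqrt{18}}\,\vol\bigcup_{v\in V}B(v,\sqrt2\,r_v).$$
\end{theorem}

Let $\delta(x,r)$ be the fraction of $B(x,r)$ covered by the balls of a packing. After a change of scale, the next corollary contains Theorem \ref{main}.

\begin{corollary}\label{density}
An $\epsilon$-graded packing with radii at most $1$ satisfies, for all $x$ and $r$,
$$\delta(x,r)\le\frac{\pi}{\sqrt{18}}\Big(1+\frac{1+\sqrt2}{r}\Big)^3.$$
\end{corollary}

\begin{proof}
The halo of a ball that meets $B(x,r)$ lies in $B(x,r+1+\sqrt2)$. Apply Theorem \ref{finite} to the finite families of such balls.
\end{proof}

This says something about every packing with bounded radii. If we delete each ball that is adjacent to a ball of more than $1+\epsilon$ times its radius, what remains is $\epsilon$-graded, and so has upper density at most $\pi/\sqrt{18}$.

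\begin{remark}
The factor $\sqrt2$ is optimal in both of its roles. Let $1\le\lambda<\sqrt2$. In the face-centered cubic packing of unit balls, the concentric balls of radius $\lambda$ miss a neighborhood of the center of each octahedral hole. So a large piece of this packing violates Theorem \ref{finite} with $\lambda$ in place of $\sqrt2$. Also, tiny balls at the centers of the holes increase the density, and are adjacent to nothing if halos are defined by $\lambda$. So Corollary \ref{density} fails as well.
\end{remark}

\begin{remark}
The proof uses compactness, and it gives no numerical value of $\epsilon$. The largest admissible value remains unknown. It is less than $\sqrt2$, because the octahedral holes admit balls of radius $\sqrt2-1$. Numerical searches have found a packing of density $0.746$ with two radii in the ratio $0.643$ \cite{HST}.
\end{remark}

The inequality has a stable form. Fix a small $\eta>0$. A \emph{block} is a set of four or six vertices that can be labelled by the graph of a tetrahedron or an octahedron, so that $h\le1+\eta$ on each edge of the graph. We identify a block $P$ with its convex hull and set
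$$\dev(P)=\sum_{\text{edges }uv}\Big(h(u,v)-1+\log^2\frac{r_u}{r_v}\Big).$$
A vertex $v$ is \emph{surrounded} if the blocks with vertex $v$ cover a neighborhood of $v$. Otherwise it is a \emph{defect}. Put $d(v)=1$ at a defect. At a surrounded vertex, let $d(v)$ be the sum of $\dev(P)$ over the blocks with that vertex.

\begin{theorem}\label{stable}
There are absolute constants $\eta,\epsilon,c>0$ such that every finite $\epsilon$-graded packing, with union of halos $U$, satisfies
$$\vol U-4\sqrt2\sum_{v\in V}r_v^3\ \ge\ c\sum_{v\in V}r_v^3\,d(v).$$
\end{theorem}

An extreme point of the convex hull of $V$ is a defect, and $4\pi/3=4\sqrt2\cdot\pi/\sqrt{18}$. So Theorem \ref{stable} implies Theorem \ref{finite}. It also settles the case of equality.

\begin{corollary}
A periodic $\epsilon$-graded packing, with finitely many balls in a period cell, has density $\pi/\sqrt{18}$ only if its balls are congruent and form a close packing of hexagonal layers.
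\end{corollary}

\begin{proof}
Theorem \ref{stable}, applied to the vertices in a large cube, gives $d(v)=0$ for all $v$. Thus $v$ is surrounded by $p$ regular tetrahedra and $q$ regular octahedra of touching congruent balls. They do not overlap (Lemma \ref{match}). Their solid angles sum to $4\pi$, and $\arccos(1/3)/\pi$ is irrational, so $(p,q)=(8,6)$. Their dihedral angles along the edges at $v$ then sum to $24\pi$. Hence each ball touches twelve balls of its own size.

By \cite[Theorem 1]{FTK}, a connected component of this contact graph is a close packing of hexagonal layers. Any further ball would be adjacent to one of its balls, and so would be too large to fit.
\end{proof}

\subsection{Outline of proofs}

Shrinking all the balls to a common radius loses a volume of order $\epsilon$ per ball. We can afford such a loss only at defects. Inside blocks we must keep the true radii.

The proof of the Kepler conjecture in \cite{DSP} rests on a function $\gamma$ of Marchal cells. We extend $\gamma$ to blocks with unequal radii. It vanishes on regular blocks, increases to first order when a gap opens, and increases to second order when the radii become unequal. Outside the blocks we use the inequalities of \cite{DSP}, averaged over a range of common radii. This produces a score at each vertex that is nonnegative at surrounded vertices and at least $-C\sqrt\epsilon$ at defects.

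It remains to find a definite positive score near each defect. If there were none, a limit would give a packing of unit balls with a defect that costs nothing. The local inequality of \cite{Kep}, with its case of equality, forces the number of defects in such a packing to grow exponentially with the distance from the origin. This is impossible.

\subsection{Organization of the Paper}

Section \ref{cells} treats congruent balls, and Section \ref{blocks} treats a single block. Section \ref{scales} combines them, and Section \ref{defects} finishes the proof. Section \ref{stars} is an appendix that puts the results of \cite{Kep,FH} into the form we need. Section \ref{calc} is an appendix of calculations. We rely on the computer-assisted theorems of Hales, but make no computer calculations of our own.

The planar analogue of Theorem \ref{main} is due to L.~Fejes T\'oth. Blind and B\"or\"oczky proved it for radii in $[0.743,1]$; see \cite{Blind} and the survey \cite{Fernique}. Upper bounds for unequal balls in space appear in \cite{LOV,FP}. To our knowledge the sharp bound was not known for any $\epsilon>0$, even with only two radii.

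For congruent balls, the non-strict form of Theorem \ref{finite} with $2$ in place of $\sqrt2$ follows from the Kepler conjecture by an argument of Betke, Henk, and Wills \cite{BHW}. Smaller factors are studied in \cite{BL}. The congruent case with $\sqrt2$ is a short step from \cite{DSP}, which we take in Section \ref{cells}. The use of Schl\"afli's formula for touching balls follows Cooper and Rivin \cite{CR}.

\section{Cells}\label{cells}

In this section every radius is $1$, and the packing may be finite or infinite. It is \emph{saturated} if every point of space is at distance less than $2$ from a vertex. Let $\Omega(u)$ be the closed Voronoi cell of $u$, and put $W(u)=\Omega(u)\cap B(u,\sqrt2)$. Partitions are understood up to null sets.

\subsection{Basic Definitions}

Let $S\subset V$ be an affinely independent set of $k$ vertices, $1\le k\le4$, with circumradius less than $\sqrt2$. If $k=4$, then $\conv S$ is a \emph{$4$-cell}. If $k\le3$, the points at distance $\sqrt2$ from every point of $S$ form a sphere of dimension $3-k$. Let $\Xi(S)$ consist of those points of this sphere that have distance at least $\sqrt2$ from every vertex. For each connected component $\Xi'$ of the interior of $\Xi(S)$ in the sphere, the closure of
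$$\bigcup_{\xi\in\Xi'}\conv(S\cup\{\xi\})$$
is a \emph{$k$-cell}. The \emph{vertices} of a cell are the points of $S$, and its \emph{edges} are the pairs in $S$. Every cell is the closure of a connected open set.

These are Marchal's cells \cite{Marchal}, \cite[Section 6.3]{DSP}. In \cite{DSP} the $1$-cells and $2$-cells are cut into smaller pieces. This does not affect the statements below, since the function $\gamma$ is proportional to the solid angle on $1$-cells, and to the dihedral angle on the $2$-cells along a given edge.

Following \cite{DSP}, set
\begin{gather*}
\sol_0=3\arccos(1/3)-\pi,\qquad \tau_0=4\pi-20\sol_0,\\
m_1=\frac{2\sqrt2\,\sol_0}{\tau_0}\approx1.012,\qquad
m_2=\frac{\sqrt2\,(6\sol_0-\pi)}{6\tau_0}\approx0.0254,
\end{gather*}
and $L(h)=\max\{0,(1.26-h)/0.26\}$. These constants satisfy
\begin{equation}\label{m12}
8m_1-96m_2=4\sqrt2.
\end{equation}
For a vertex $u$ of a cell $X$, define
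\begin{equation}\label{gamma}
\gamma_u(X)=\vol(X\cap W(u))-\frac{2m_1}{\pi}r_u^3\sol(X,u)
+\frac{4m_2}{\pi}r_u^3\sum_{v}\dih(X,uv)L(h(u,v)).
\end{equation}
Here $\sol$ and $\dih$ are the solid and dihedral angles, and the sum runs over the edges $uv$ of $X$ at $u$. The factors $r_u^3$ are included for later use. Let $\gamma(X)$ be the sum of $\gamma_u(X)$ over the vertices of $X$.

An edge $e$ is \emph{critical} if $h(e)\in[h_-,h_+]$, where $h_-\approx1.23175$ and $h_+=1.3254$ are the constants of \cite[Definitions 6.70, 6.88]{DSP}. Let $\nu(X)$ be the number of critical edges of $X$. If $X$ is a $4$-cell with exactly two critical edges $e,e'$, and they are opposite, put
$$\beta(e,X)=0.005\,\frac{(h(e')-1.26)^2-(h(e)-1.26)^2}{(h_+-1.26)^2}.$$
In all other cases put $\beta(e,X)=0$.

\subsection{The Cell Inequalities}

\begin{proposition}\label{hales}
Let $u$ be a vertex of a packing of unit balls.
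\begin{enumerate}
\item For a cell $X$ with vertex $u$, let $X_u$ be the part of $X$ that is no farther from $u$ than from any other vertex of $X$. The sets $X_u$ partition $W(u)$. The solid angles of these cells at $u$ sum to $4\pi$. If $|u-v|<\sqrt8$, their dihedral angles along $uv$ sum to $2\pi$.
\item If $X$ is a cell with vertex $u$ and $\nu(X)=0$, then $\gamma(X)\ge0$.
\item If $e$ is a critical edge at $u$, then $\sum_X\big(\gamma(X)/\nu(X)+\beta(e,X)\big)\ge0$, where $X$ runs over the cells with edge $e$.
\item $\sum_{v\ne u}L(h(u,v))\le12$.
\end{enumerate}
\end{proposition}

For saturated packings these are results of Hales: see Section 6.3, Lemma 6.92, Theorem 6.93, and Lemma 6.95 of \cite{DSP}. Each statement depends only on $V\cap B(u,\sqrt8)$. So the general case follows from the next lemma. Note that by Part 1, distinct cells have disjoint interiors.

\begin{lemma}
For each $u\in V$ there is a saturated packing $V'$ such that $V'\cap B(u,\sqrt8)=V\cap B(u,\sqrt8)$.
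\end{lemma}

\begin{proof}
Take $u=0$ and start with $V\cap B(0,\sqrt8)$. Suppose that some $x\in B(0,\sqrt8)$ has distance at least $2$ from every current vertex $w$. Since $|x|\ge2$ and $|w|^2\le8$,
$$2x\cdot w\le|x|^2+|w|^2-4\le2|x|^2.$$
Thus $|tx-w|$ increases for $t\ge1$, and we may add the vertex $\sqrt8\,x/|x|$. After finitely many steps there is no such $x$. Any saturation of the resulting packing has the required property.
\end{proof}

\subsection{Shares}

Define the \emph{share} of a vertex $u$ in a $k$-cell $X$ by $s_u(X)=\gamma(X)/k$ if $\nu(X)=0$. Otherwise put
$$s_u(X)=\frac12\sum_e\Big(\frac{\gamma(X)}{\nu(X)}+\beta(e,X)\Big),$$
where $e$ runs over the critical edges of $X$ at $u$. The shares in $X$ sum to $\gamma(X)$. So the numbers $\kappa_u(X)=\gamma_u(X)-s_u(X)$ sum to zero.

For a family $\mathcal F$ of cells, put
$$t(u,w)=\sum_X\frac{\kappa_u(X)-\kappa_w(X)}{k(X)},$$
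where $X$ runs over the cells in $\mathcal F$ that have both $u$ and $w$ as vertices, and $k(X)$ is the number of vertices of $X$. This function is antisymmetric and vanishes unless $u$ and $w$ are adjacent. It is bounded by an absolute constant, because $2$-cells contribute nothing by symmetry, and the $3$-cells and $4$-cells at $u$ are bounded in number and size.

\begin{lemma}\label{share}
Suppose that $\mathcal F$ contains every cell with a critical edge at $u$. Let $\omega$ be the total solid angle of the $1$-cells in $\mathcal F$ with vertex $u$. Then
$$\vol W(u)-4\sqrt2-\sum_{X\notin\mathcal F}\gamma_u(X)\ \ge\ \sum_wt(u,w)+\frac\omega4,$$
where $X$ runs over cells with vertex $u$.
\end{lemma}

\begin{proof}
By Proposition \ref{hales}(1),(4) and Equation (\ref{m12}),
$$\vol W(u)-4\sqrt2-\sum_X\gamma_u(X)=8m_2\Big(12-\sum_{v\ne u}L(h(u,v))\Big)\ge0.$$
Next,
$$\sum_{X\in\mathcal F}\gamma_u(X)=\sum_wt(u,w)+\sum_{X\in\mathcal F}s_u(X).$$
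In the last sum, the cells with $\nu(X)>0$ have a nonnegative total by Proposition \ref{hales}(3). Every other term is nonnegative by Proposition \ref{hales}(2). A $1$-cell contributes $(\sqrt8/3-2m_1/\pi)\sol(X,u)\ge\sol(X,u)/4$.
\end{proof}

If $V$ is finite and $\mathcal F$ contains all the cells, summing over $u$ gives $\vol U\ge4\sqrt2\,|V|$.

\section{Blocks}\label{blocks}

From now on $V$ is a finite $\epsilon$-graded packing, and $\eta$ and $\epsilon$ are sufficiently small. The letters $c$ and $C$ denote positive constants that do not depend on the packing or on $\epsilon$. The number of vertices adjacent to a given vertex is at most $C$. We count \emph{steps} between vertices in the adjacency graph.

\subsection{Basic Definitions}

The \emph{power} of a vertex $v$ at a point $x$ is $|x-v|^2-2r_v^2$. Let $W(u)$ be the set of points in the halo of $u$ at which $u$ has the least power. Only vertices adjacent to $u$ affect this set. The sets $W(u)$ partition $U$, and for unit radii they are the sets of Section \ref{cells}. For a block $P$, define $\gamma_u(P)$ by Formula (\ref{gamma}), and let $\gamma(P)$ be the sum of these over the vertices of $P$.

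\begin{lemma}\label{shape}
Rescale each block so that one of its radii is $1$. As $\eta,\epsilon\to0$, blocks tend uniformly to regular tetrahedra and octahedra of edge $2$.
\end{lemma}

\begin{proof}
In a limit, all distances are at least $2$ and all edges have length $2$. The tetrahedral case is clear. In the octahedral case, two opposite vertices are at distance $2$ from the other four. These four are distinct points of a circle with equal consecutive distances, so they form a square.
\end{proof}

We shall use the following identity. If points $v_i$ lie at distance $R$ from the origin and $x=\sum\lambda_iv_i$ is a convex combination, then for every $w$,
\begin{equation}\label{convex}
|x-w|^2=\sum\lambda_i|v_i-w|^2-(R^2-|x|^2).
\end{equation}

\begin{lemma}\label{own}
For a vertex $u$ of a block $P$, the set $P\cap W(u)$ is unchanged if all vertices other than those of $P$ are deleted.
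\end{lemma}

\begin{proof}
Let $x\in P$, and let $w$ be adjacent to $u$ but not a vertex of $P$. We must show that some vertex of $P$ has smaller power at $x$ than $w$ has. By compactness it suffices to prove this strict inequality for unit radii and a regular $P$ of edge $2$, centered at the origin.

Here $R^2\le2$. Taking $w=x$ in (\ref{convex}) gives $\min|x-v_i|^2\le R^2-|x|^2$. For the given $w$, the identity gives $|x-w|^2\ge4-R^2+|x|^2$. The inequality is therefore strict unless $P$ is an octahedron, $x=0$, and $|w|=\sqrt2$. But then $w$ is at distance less than $2$ from a vertex of $P$.
\end{proof}

\subsection{The Block Inequality}

\begin{proposition}\label{block}
Every block $P$ with vertex $u$ satisfies $\gamma(P)\ge c\,r_u^3\dev(P)$.
\end{proposition}

\begin{proof}
Put $y_e=h(e)-1\ge0$ on the edges and $\phi_v=\log r_v$ on the vertices. Rescale so that $\sum\phi_v=0$. The regular tetrahedron and octahedron are infinitesimally rigid, with no redundant edge. So near the regular shape, $P$ is an analytic function of $(y,\phi)$.

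By Lemma \ref{own}, the volume terms in $\gamma(P)$ sum to $\vol P-\vol P'$, where $P'$ is the part of $P$ outside the halos of its vertices. Thus $\gamma(P)=F(y,\phi)-\vol P'$, where
\begin{equation}\label{F}
F=\vol P-\frac{2m_1}{\pi}\sum_vr_v^3\sol(P,v)
+\frac{4m_2}{\pi}\sum_{e=vw}(r_v^3+r_w^3)\dih(P,e)\Big(1-\frac{y_e}{0.26}\Big).
\end{equation}
Lemma \ref{taylor} shows that
$$F=a\sum_ey_e+Q(\phi)+O(|y|^2+|y||\phi|+|\phi|^3),$$
where $a>0$ and $Q$ is positive definite on $\sum\phi_v=0$.

For a tetrahedron, $P'$ is empty. For an octahedron, put $s=|y|+|\phi|$, and place the vertices within $O(s)$ of the points $\pm\sqrt2\,\mathbf e_i$. If $x\in P$, then $\|x\|_1\le2$. The squared distance from $x$ to the nearest of these six points is
$$2+|x|^2-\sqrt8\,\|x\|_\infty\le2-(\sqrt8-2)\|x\|_\infty.$$
For $x\in P'$ this is at least $2-O(s)$, so $\|x\|_\infty=O(s)$. Hence $\vol P'=O(s^3)$.

Since each $y_e$ is nonnegative, it follows that $\gamma(P)\ge c(\sum y_e+|\phi|^2)$ when $\eta$ and $\epsilon$ are small. This is the assertion.
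\end{proof}

\section{From Unequal to Equal Radii}\label{scales}

\subsection{Scales}

For an integer $j$, put $\rho_j=(1+\epsilon)^j$. Let $V_j$ be the set of vertices with $r_v\ge\rho_j$, regarded as a packing of balls of the common radius $\rho_j$. After rescaling, Section \ref{cells} applies to $V_j$.

Put $M=\lceil\epsilon^{-1/2}\rceil$. For $u\in V$, let $J(u)$ consist of the $M$ largest integers $j$ with $\rho_{j+2}\le r_u$. If $u$ and $w$ are adjacent, then $J(u)$ and $J(w)$ differ by a shift of at most one. If $j\in J(u)$, every vertex $v$ within two steps of $u$ lies in $V_j$ and satisfies
\begin{equation}\label{close}
\rho_j\le r_v\le(1+C\sqrt\epsilon)\rho_j.
\end{equation}
This applies in particular to the vertices of the blocks at $u$.

\begin{lemma}\label{match}
Let $P$ be a block with vertex $u$, and let $j\in J(u)$. A cell of $V_j$ that meets the interior of $P$ lies in $P$, and its vertices are vertices of $P$. Distinct blocks with vertex $u$ have disjoint interiors.
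\end{lemma}

\begin{proof}
Rescale so that $\rho_j=1$. A face $\Delta$ of $P$ is nearly equilateral of side $2$. By (\ref{convex}), its circumcenter is closer to the vertices of $\Delta$ than to any other vertex of $V_j$. Move from the circumcenter along either normal to $\Delta$. Stop when the distance to the vertices of $\Delta$ reaches $\sqrt2$, or earlier if a fourth vertex becomes equally close. In the first case we obtain a $3$-cell with face $\Delta$, and in the second a $4$-cell. So $\Delta$ is a face of a cell on each of its sides.

Since cells do not overlap, the interior of a cell cannot meet $\partial P$. That interior is connected, so a cell that meets the interior of $P$ lies in $P$. Each point of $P$ is at distance less than $2$ from a vertex of $P$. Hence $P$ contains no other vertex of $V_j$.

Let $P_1$ be another block at $u$. If a face of $P_1$ meets the interior of $P$, the cells on that face lie in $P$. The face is then a nearly equilateral triangle spanned by vertices of $P$. So it is a face of $P$, which is a contradiction. The same holds with the blocks interchanged. Two convex bodies with these properties are equal or have disjoint interiors.
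\end{proof}

\subsection{Transfers}

Call a cell $X$ of $V_j$ \emph{free} if it does not lie in any block whose vertices include those of $X$. Let $t_j$ be the function $t$ of Section \ref{cells} for the family of free cells of $V_j$. Thus $|t_j|\le C\rho_j^3$. For adjacent vertices $u,w$ of $V$, put
$$T(u,w)=\frac1M\sum_{j\in J(u)\cap J(w)}t_j(u,w).$$
For all other pairs put $T(u,w)=0$. The function $T$ is antisymmetric, and $|T(u,w)|\le Cr_u^3$.

If $u$ is surrounded and $j\in J(u)$, every cell of $V_j$ with vertex $u$ meets the interior of a block at $u$. By Lemma \ref{match}, no such cell is free. Therefore
\begin{equation}\label{support}
T(u,w)=0\quad\text{unless $u$ and $w$ are both defects.}
\end{equation}

\subsection{The Score}

Below, $P$ runs over the blocks with vertex $u$, and $|P|$ is the number of its vertices. Define
\begin{align*}
E(u)&=\vol W(u)-4\sqrt2\,r_u^3-\sum_P\gamma_u(P),\\
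r_u^3\,\psi(u)&=E(u)-\sum_wT(u,w)+\sum_P\frac{\gamma(P)}{|P|}.
\end{align*}
We call $\psi(u)$ the \emph{score} of $u$. When we sum over $u$, the transfers and the block terms cancel:
\begin{equation}\label{total}
\sum_ur_u^3\,\psi(u)=\vol U-4\sqrt2\sum_ur_u^3.
\end{equation}
Let $\omega(u)$ be the minimum, over $j\in J(u)$, of the total solid angle of the free $1$-cells of $V_j$ with vertex $u$.

\begin{lemma}\label{score}
If $u$ is surrounded, then $\psi(u)\ge c\,d(u)$. For every vertex $u$,
$$\psi(u)\ge c\sum_P\dev(P)+\frac{\omega(u)}8-C\sqrt\epsilon.$$
\end{lemma}

\begin{proof}
Suppose that $u$ is surrounded. The blocks at $u$ do not overlap, so their solid angles sum to $4\pi$, and their dihedral angles along any edge sum to at most $2\pi$. They have at most twelve edges at $u$, by Proposition \ref{hales}(4) applied to $V_j$ with $j\in J(u)$. Since $L\le1$ on these edges, Equation (\ref{m12}) gives
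$$E(u)\ge(-4\sqrt2+8m_1-96m_2)\,r_u^3=0.$$
The first assertion follows from (\ref{support}) and Proposition \ref{block}.

Now let $u$ be arbitrary, and let $j\in J(u)$. Define $W_j(u)$ and $E_j(u)$ in the same way as $W(u)$ and $E(u)$, with the same blocks, but with the vertices of $V_j$ and the common radius $\rho_j$. Each of $W(u)$ and $W_j(u)$ is cut from a ball about $u$ by one half-space for each vertex adjacent to $u$. By (\ref{close}), corresponding boundaries are within $C\sqrt\epsilon\,r_u$ of each other. The angles of the blocks do not change, and $L$ is Lipschitz. Hence
\begin{equation}\label{compare}
|E(u)-E_j(u)|\le C\sqrt\epsilon\,r_u^3.
\end{equation}

Work in $V_j$. A pair of vertices of a block at $u$ has $h$ close to $1$ or to $\sqrt2$. So the pair is not critical, and $L$ vanishes on the diagonals of an octahedron. In particular, every cell with a critical edge at $u$ is free. By Lemma \ref{match} and Proposition \ref{hales}(1), $\gamma_u(P)$ is the sum of $\gamma_u(X)$ over the cells $X\subset P$ with vertex $u$. Each cell at $u$ that is not free lies in exactly one block at $u$. Lemma \ref{share} therefore gives
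$$E_j(u)\ge\sum_wt_j(u,w)+\rho_j^3\,\omega(u)/4.$$

Average this over $j\in J(u)$. For each $w$ adjacent to $u$, at most one of these indices is missing from $J(w)$. So the average of $\sum_wt_j(u,w)$ differs from $\sum_wT(u,w)$ by at most $Cr_u^3/M$. Now apply (\ref{compare}) and Proposition \ref{block}.
\end{proof}

\section{The Cost of a Defect}\label{defects}

Fix $\eta$ so small that the preceding results hold.

\begin{proposition}\label{cost}
There are constants $n_0,c_0,\epsilon_0>0$ with the following property. If $\epsilon\le\epsilon_0$, then every defect of a finite $\epsilon$-graded packing is within $n_0$ steps of a vertex with score at least $c_0$.
\end{proposition}

The next two subsections give the proof.

\subsection{A Limit Packing}

Suppose that the proposition fails. Then for each $n$ there are $\epsilon_n\le1/n$ and a finite $\epsilon_n$-graded packing with a defect such that $\psi<1/n$ at all vertices within $n$ steps of it. Place this defect at the origin, with radius $1$.

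For fixed $k$, the vertices within $k$ steps of the origin are bounded in number and position, and their radii tend to $1$. Pass to a diagonal subsequence and label the vertices so that, for each $k$, the adjacencies, blocks, and defects among these vertices are eventually independent of $n$. We may also assume that their positions and the numbers $T(u,w)$ converge. We keep the same symbols for the limits.

The limiting positions form a packing $\Lambda$ of unit balls. Let $Z\subset\Lambda$ be the set of limits of defects, so that $0\in Z$. The limiting function $T$ is bounded and antisymmetric. It vanishes unless $u,w\in Z$ and $|u-w|\le\sqrt8$.

\begin{lemma}\label{limit}
The packing $\Lambda$ is saturated. Every vertex of $\Lambda\setminus Z$ is surrounded by regular blocks of edge $2$. For every $u\in\Lambda$,
$$\vol\Omega(u)=4\sqrt2+\sum_wT(u,w).$$
\end{lemma}

\begin{proof}
By Lemma \ref{score}, the numbers $\psi(u)$, $\omega(u)$, and $\dev(P)$ tend to zero for each fixed vertex and block. So every block converges to a regular one, which proves the second assertion. For a regular block, $\gamma(P)=F(0,0)=0$. By Lemma \ref{own} and symmetry, each $\gamma_u(P)$ is zero as well. These quantities are continuous, so the definition of $\psi$ gives
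$$\vol\big(\Omega(u)\cap B(u,\sqrt2)\big)=4\sqrt2+\sum_wT(u,w).$$

It remains to show that $\Omega(u)$ lies within distance $\sqrt2$ of $u$. Otherwise some interior point $\xi$ of $\Omega(u)$ has $|\xi-u|=\sqrt2$. This point is farther than $\sqrt2$ from every other vertex, so it lies outside the regular blocks at $u$. Consider a sufficiently small fixed cap of directions about $\xi-u$. For large $n$ and all $j\in J(u)$, the corresponding cap at distance $\sqrt2\rho_j$ from $u$ belongs to a $1$-cell of $V_j$ and misses the blocks at $u$. That cell is free. This contradicts $\omega(u)\to0$.
\end{proof}

\subsection{Growth of the Set of Defects}

Apply Lemma \ref{local} of the appendix to $\Lambda$. With Lemma \ref{limit}, it gives
\begin{equation}\label{div}
0\le G(u)=\sum_wH(u,w),\qquad H=T+t^*.
\end{equation}
The function $H$ is bounded and antisymmetric. There is a constant $K\ge3$ such that $H(u,w)=0$ unless both $w$ and some point of $Z$ lie within distance $K$ of $u$.

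We claim that for some $c_1>0$, every $z\in Z$ is within distance $3$ of a vertex where $G\ge c_1$. Choose $\theta>0$ much smaller than $\eta$, and take $c_1$ from Lemma \ref{local}(3). If the claim fails at $z$, then $z$ and eighteen other vertices are within $\theta$ of a standard cluster about $z$. For large $n$, the corresponding vertices of the $n$th packing span fourteen blocks that cover a neighborhood of $z$. Then $z$ is not a defect, which is a contradiction.

Let $N(r)$ be the number of points $z\in Z$ with $|z|\le r$. Sum (\ref{div}) over $|u|\le r+2K$. By the claim, the sum of $G$ is at least $cN(r)$. On the right, only pairs with $|u|\le r+2K<|w|$ survive. For each nonzero term, $u$ and $w$ are within a bounded distance of some $z\in Z$ with $r<|z|\le r+3K$. Hence
$$cN(r)\le C\big(N(r+3K)-N(r)\big)\qquad(r\ge0).$$
Since $N(0)=1$, the function $N$ grows exponentially. But $\Lambda$ is a packing of unit balls, so $N(r)\le(r+1)^3$. This contradiction proves Proposition \ref{cost}.

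\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{stable}]
Let $D$ be the sum of $r_v^3$ over the defects. Write the left side of (\ref{total}) as $\Sigma_+-\Sigma_-$, separating the positive terms from the negative ones. Lemma \ref{score} gives
$$\Sigma_-\le C\sqrt\epsilon\,D,\qquad
\Sigma_+\ge c\sum_{v\text{ surrounded}}r_v^3\,d(v).$$
A vertex is within $n_0$ steps of a bounded number of others, and their radii are within a factor $2^{n_0}$ of its own. So Proposition \ref{cost} gives $\Sigma_+\ge c_2D$, with $c_2>0$ independent of $\epsilon$.

Choose $\epsilon\le\epsilon_0$ so that $C\sqrt\epsilon\le c_2/2$. Then $\Sigma_+-\Sigma_-\ge\Sigma_+/2$. The two lower bounds for $\Sigma_+$ now give the theorem.
\end{proof}

\section{Appendix. A Review of Decomposition Stars}\label{stars}

Let $\Lambda$ be a saturated packing of unit balls. Ferguson and Hales attach to each vertex $v$ a decomposition star $D(v)$, with a score $\sigma(D(v))$. Let $\doct$ be the density of a regular octahedron of edge $2$, and write $8\pt=16\pi/3-16\sqrt2\,\doct$. We use two facts.

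\smallskip
\noindent\textbf{The maximum} \cite[Theorems 1.6, 1.7, and the appendix on colored spaces]{Kep}.
The stars form a compact space. On it, $\sigma$ is continuous, as are the positions of the vertices recorded in a star. The maximum of $\sigma$ is $8\pt$. At a maximum, the vertices within distance $2.51$ of the center form the twelve-point kissing arrangement of the face-centered cubic (fcc) or hexagonal-close (hcp) packing.

\smallskip
\noindent\textbf{The form of the score} \cite[Sections 2, 3, and the proof of Proposition 3.14]{FH}, \cite[Sections 2, 4]{Lag}.
Space is partitioned into regions $Y$ of bounded diameter, and a bounded number of them meet any unit ball. Some regions are simplices with vertices in $\Lambda$. Each of these has five edges of length at most $2.51$ and a sixth of length at most $\sqrt8$. The remaining regions are the $V$-cells, one for each vertex. They are the Voronoi cells with the simplices removed, modified only near a simplex whose circumcenter lies outside it.

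The score is a sum $\sigma(D(v))=\sum_Y\sigma(Y,v)$ of bounded terms, which vanish when $v$ is farther from $Y$ than a fixed constant. The score of a $V$-cell goes entirely to its own vertex, and that of a simplex goes to its four vertices. For each region,
\begin{equation}\label{apportion}
\sum_v\sigma(Y,v)=\frac43\sum_v\sol(Y,v)-4\doct\vol Y.
\end{equation}
The four terms of a regular tetrahedron are equal. The four terms of a quarter of a regular octahedron of edge $2$ are zero.

\smallskip
A \emph{standard cluster} about $z$ consists of $z$, an fcc or hcp kissing arrangement about $z$, and the mirror images of $z$ in the six square faces of the arrangement. These nineteen points span eight regular tetrahedra and six regular octahedra that surround $z$.

\begin{lemma}\label{local}
There are a bounded antisymmetric function $t^*$ on $\Lambda\times\Lambda$ and an absolute constant $K$ with the following properties.
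\begin{enumerate}
\item $G(u):=\vol\Omega(u)-4\sqrt2+\sum_wt^*(u,w)\ge0$ for all $u$.
\item We have $t^*(u,w)=0$ if $|u-w|>K$, or if all vertices within distance $K$ of $u$ are surrounded by regular blocks of edge $2$.
\item For every $\theta>0$ there is $c_1>0$ such that, if $G<c_1$ at all vertices within distance $3$ of a vertex $z$, then some standard cluster about $z$ has each of its points within $\theta$ of a vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
$$4\doct\,\kappa(Y,v)=\tfrac43\sol(Y,v)-4\doct\vol(Y\cap\Omega(v))-\sigma(Y,v).$$
By (\ref{apportion}), $\sum_v\kappa(Y,v)=0$. These terms vanish except on the set $N_Y$ of vertices within some fixed distance of $Y$. Define
$$t^*(u,w)=\sum_{Y:\ u,w\in N_Y}\frac{\kappa(Y,u)-\kappa(Y,w)}{|N_Y|}.$$
This function is bounded, antisymmetric, and of bounded range. Also $\sum_wt^*(u,w)=\sum_Y\kappa(Y,u)$, so
$$4\doct\,G(u)=8\pt-\sigma(D(u))\ge0.$$

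Suppose that all vertices within a large fixed distance of $Y$ are surrounded by regular blocks. The Voronoi cell of such a vertex lies in its blocks, so the blocks tile a large neighborhood of $Y$. The simplices of the partition that occur there are regular tetrahedra and quarters of regular octahedra. Each contains its circumcenter, so the $V$-cells are unmodified, and $\kappa=0$ on them. On a regular tetrahedron, the four values of $\kappa$ are equal and sum to zero. The part of a quarter that lies in the Voronoi cell of one of its vertices has density $\doct$, by the symmetry of the octahedron. So $\kappa=0$ on quarters also. This proves Part 2.

If Part 3 fails, take a sequence of counterexamples with $c_1\to0$ and pass to a limit. By compactness of the space of stars, in the limit $z$ and each of its twelve neighbors has an exact fcc or hcp kissing arrangement. Let $p_1p_2p_3p_4$ be a square in the arrangement about $z$. The points $p_2$ and $p_4$ belong to the arrangement about $p_1$ and are at distance $\sqrt8$. In either arrangement, such a pair is a diagonal of a square face. The other corners of that face are the two points at distance $2$ from $p_1,p_2,p_4$. These are $z$ and its mirror image in the square $p_1p_2p_3p_4$. So the limit contains a standard cluster about $z$, which is a contradiction.
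\end{proof}

\section{Appendix. Calculations}\label{calc}

We expand the function $F(y,\phi)$ of Equation (\ref{F}) at the origin.

\begin{lemma}\label{taylor}
For both kinds of block, $F$ and its first derivatives in $\phi$ vanish at the origin. The derivatives $\partial F/\partial y_e$ there are equal and positive. The quadratic part $Q(\phi)$ of $F(0,\phi)$ is positive definite on $\sum\phi_v=0$.
\end{lemma}

\begin{proof}
Let $k$ be the number of edges at a vertex, $A$ the volume of the regular block, and $\Theta$ its solid angle. For the tetrahedron and the octahedron, respectively,
$$(k,A,\Theta)=\Big(3,\frac{2\sqrt2}3,\sol_0\Big),\qquad
\Big(4,\frac{8\sqrt2}3,\frac{4\pi-8\sol_0}6\Big).$$
Put
$$b=\frac{2m_1-4m_2}{\pi}=\frac{2\sqrt2}{3\tau_0}\approx0.612.$$
The dihedral angles at $v$ sum to $\sol(P,v)+(k-2)\pi$. Substitution of the constants gives $b\Theta-4m_2(k-2)=A/|P|$ in both cases. Hence
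\begin{equation}\label{F0}
F(0,\phi)=\vol P-\frac A{|P|}\sum_vr_v^3-b\sum_vr_v^3\big(\sol(P,v)-\Theta\big),
\end{equation}
and $F(0,0)=0$.

\emph{First derivatives.} The function $F$ is invariant under the symmetries of the regular block, which are transitive on vertices and on edges. Adding $t$ to every $\phi_v$ multiplies $F$ by $e^{3t}$. So the derivatives in $\phi$ are equal and sum to zero, and $Q$ is unchanged by adding a constant to $\phi$.

The sum of the equal derivatives $\partial F/\partial y_e$ is found by dilating $P$ with the radii fixed. It is
$$3A-\frac{8m_2}{0.26\,\pi}\sum_e\dih(P,e).$$
The coefficient of the sum is less than $1/4$. The sum is less than $8$ for the tetrahedron and less than $24$ for the octahedron. So the expression exceeds $2\sqrt2-2$ or $8\sqrt2-6$, and is positive.

\emph{The solid angle term.} Take $y=0$ and $\phi=tx$, and write $\sol(P,v)=\Theta+p_vt+q_vt^2+O(t^3)$. Schl\"afli's formula states that the sum over the edges of length times change of dihedral angle is zero. The lengths are $r_v+r_w$, so it reads $\sum_vr_v\,d\sol(P,v)=0$. This gives $\sum p_v=0$ and $\sum(2q_v+x_vp_v)=0$. Therefore
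\begin{equation}\label{schlafli}
\sum_vr_v^3\big(\sol(P,v)-\Theta\big)=\frac52\,t^2\sum_vx_vp_v+O(t^3).
\end{equation}

Consider a pyramid over a regular $k$-gon of side $2$, with lateral edges $1+e^t$. Its face angle $\alpha$ at the apex and its lateral dihedral angle $\vartheta$ satisfy
$$\sin\frac\alpha2=\frac1{1+e^t},\qquad
\sin\frac\vartheta2=\frac{\cos(\pi/k)}{\cos(\alpha/2)}.$$
At $t=0$ these give $\vartheta'=-\frac13\tan(\vartheta/2)$. So the derivative $k\vartheta'$ of the solid angle at the apex is $-1/\sqrt2$ for $k=3$, and $-4\sqrt2/3$ for $k=4$. Up to $O(t^3)$, the volume of the pyramid is
$$\frac{2\sqrt2}3\Big(1+\frac34t+\frac9{32}t^2\Big)\quad(k=3),\qquad
\frac{4\sqrt2}3\Big(1+t+\frac14t^2\Big)\quad(k=4).$$

\emph{The tetrahedron.} The symmetry group acts irreducibly on $\sum\phi_v=0$, so one test vector suffices. For $x=(1,0,0,0)$, Equations (\ref{F0}) and (\ref{schlafli}) give
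$$Q(x)=-\frac{9\sqrt2}{16}+\frac{5\sqrt2}4\,b=\frac{\sqrt2}{16}(20b-9)>0.$$

\emph{The octahedron.} The space $\sum\phi_v=0$ is the sum of its even and odd parts under the central symmetry. These are irreducible and are orthogonal with respect to $Q$. Let $x$ be $1$ at one vertex, $\pm1$ at the opposite vertex, and $0$ elsewhere. Up to adding a constant, the two signs give nonzero vectors in the two parts. The block is a union of two square pyramids, and for either sign
$$Q(x)=-\frac{10\sqrt2}3+\frac{20\sqrt2}3\,b=\frac{10\sqrt2}3(2b-1)>0.\qedhere$$
\end{proof}

\end{document}
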